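\documentclass[reqno,11pt,centertags]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\arcoth}{arcoth}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
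\newtheorem{example}[theorem]{Example}

\title{Sharp Remez inequality on the sphere and on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Remez problem asks how large a polynomial can be if its modulus is at most $1$ on a set of prescribed measure. Exact answers are known for the interval, the circle and convex cones. We solve the problem for the sphere and for the Euclidean ball, in every dimension, for every degree and for every value of the measure. The extremal set is a zone between two parallel hyperplanes, the extremal polynomial is a Chebyshev polynomial of one coordinate, and both are unique up to symmetry. We also solve the pointwise problem at all real points outside the open ball. The proof rests on a sharp inequality on the two-dimensional sphere, which is obtained by sweeping the sphere with a family of circles adapted to the polynomial.
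\end{abstract}

\section{Introduction}

Remez \cite{Remez} found the largest possible norm on $[-1,1]$ of a polynomial bounded by $1$ on a subset of given length. Eichinger and Yuditskii \cite{EY}, answering a question of Andrievskii, studied its largest possible value at a given point. This paper is concerned with both questions in several variables.

\begin{problem}\label{prob}
Let $X$ be the unit sphere $\bbS^d\subset\bbR^{d+1}$ or the closed unit ball $\bbB^d\subset\bbR^d$, and let $\sigma$ be the surface measure or the volume on $X$, normalized by $\sigma(X)=1$. Denote by $\cP_n$, $n\ge1$, the complex polynomials of total degree at most $n$. Given $\delta\in(0,1)$, call $P\in\cP_n$ \emph{admissible} if $|P|\le1$ on some measurable $E\subset X$ with $\sigma(E)\ge1-\delta$. Determine
\[
L_{n,\delta}(x_0,X)=\sup\{|P(x_0)|:\ P\text{ is admissible}\},\qquad
\cL_{n,\delta}(X)=\sup_{x_0\in X}L_{n,\delta}(x_0,X).
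\]
\end{problem}

Three comments describe what was known. Throughout, $\fT_n$ is the Chebyshev polynomial, $\fT_n(\cosh u)=\cosh nu$.
\begin{enumerate}
\item For $d=1$ the Remez constants are
\[
\cL_{n,\delta}(\bbB^1)=\fT_n\Big(\frac{1+\delta}{1-\delta}\Big),\qquad
\cL_{n,\delta}(\bbS^1)=\fT_{2n}\Big(\sec\frac{\pi\delta}{2}\Big).
\]
The first formula is due to Remez, and the second to Tikhonov and Yuditskii \cite{TY}.
\item Brudnyi and Ganzburg \cite{BG} proved that for every convex body in $\bbR^d$ the Remez constant is at most
\begin{equation}\label{eq:BG}
\fT_n\Big(\frac{1+\delta^{1/d}}{1-\delta^{1/d}}\Big).
\end{equation}
This bound is attained for cones; for weighted versions see \cite{Fr,Ga2}. For the ball it is not even of the right order. As $\delta\to0$, the exponential rate of \eqref{eq:BG} in $n$ is of order $\delta^{1/(2d)}$, while the true order is $\delta^{1/(d+1)}$, see Kro\'o and Schmidt \cite{KS} and Kro\'o \cite{Kr}.
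\item Estimates on the sphere, with unspecified or non-sharp constants, can be found in \cite{CH,DV,Ga1,KSY}. For instance, Dicke and Veseli\'c \cite{DV} obtain $\cL_{n,\delta}(\bbS^d)\le(c_d/(1-\delta))^{2n}$.
\end{enumerate}
To our knowledge, the exact constant was not known for any sphere or ball of dimension $d\ge2$. We find it for all of them. From now on $d\ge2$.

A coordinate function on $X$ is distributed on $[-1,1]$ with the density
\begin{equation}\label{eq:w}
w_\alpha(t)=c_\alpha(1-t^2)^\alpha,\qquad
\alpha=\frac{d-2}{2}\ \text{ for }\bbS^d,\qquad \alpha=\frac{d-1}{2}\ \text{ for }\bbB^d,
\end{equation}
where $c_\alpha=\Gamma(\alpha+3/2)/(\sqrt\pi\,\Gamma(\alpha+1))$.

\begin{definition}\label{def}
Let $\alpha\ge0$, $\delta\in(0,1)$ and $t_0\ge1$. The \emph{Remez interval} is the set
\[
[a,b]=\{t\in[-1,1]:\ (t_0-t)w_\alpha(t)\ge\lambda\},
\]
where $\lambda>0$ is chosen so that $\int_a^bw_\alpha\,\dd t=1-\delta$. We put
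\[
R_n(t)=\fT_n\Big(\frac{2t-a-b}{b-a}\Big),\qquad
\xi_{\alpha,\delta}(t_0)=\frac{2t_0-a-b}{b-a},\qquad \xi_{\alpha,\delta}=\xi_{\alpha,\delta}(1).
\]
\end{definition}

For $\alpha=0$ the Remez interval is $[-1,1-2\delta]$. For $\alpha>0$ the function $(t_0-t)w_\alpha(t)$ is strictly log-concave and vanishes at $\pm1$. Hence $-1<a<b<1$ is the only solution of
\begin{equation}\label{eq:level}
(t_0-a)(1-a^2)^\alpha=(t_0-b)(1-b^2)^\alpha,\qquad \int_a^bw_\alpha\,\dd t=1-\delta .
\end{equation}
The first equation gives $a^2>b^2$. So in all cases
\begin{equation}\label{eq:ab}
a+b<0,\qquad b<1,
\end{equation}
and $a,b$ depend continuously on $\delta$.

The main result is proved in Section \ref{sec:Reduction}.

\begin{theorem}\label{thm:main}
Let $X=\bbS^d$ or $X=\bbB^d$, $d\ge2$, let $\alpha$ be as in \eqref{eq:w}, and let $t_0=1$. For all $n\ge1$ and $\delta\in(0,1)$,
\[
\cL_{n,\delta}(X)=\fT_n(\xi_{\alpha,\delta}).
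\]
Suppose that $P\in\cP_n$, $|P|\le1$ on $E\subset X$, $\sigma(E)\ge1-\delta$, and $|P(x_0)|=\fT_n(\xi_{\alpha,\delta})$ at a point $x_0\in X$. Then $|x_0|=1$,
\[
P(x)=e^{i\gamma}R_n(\langle x,x_0\rangle)\quad\text{on }X,\qquad\gamma\in\bbR,
\]
and $E$ agrees with the zone $\{x\in X: a\le\langle x,x_0\rangle\le b\}$ up to a null set.
\end{theorem}

In particular,
\[
\cL_{n,\delta}(\bbS^2)=\fT_n\Big(\frac{1+\delta}{1-\delta}\Big),
\]
so the two-dimensional sphere has the same Remez constant as the interval, and its extremal sets are caps. In all other cases the extremal set omits two opposite caps of different sizes. By affine invariance, the result for the ball covers all ellipsoids.

On the sphere, $L_{n,\delta}(x_0,\bbS^d)$ is the same for all $x_0\in\bbS^d$, so Theorem \ref{thm:main} also answers the pointwise question. For the ball we have the following.

\begin{theorem}\label{thm:ext}
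Let $x_0\in\bbR^d$, $d\ge2$, $t_0=|x_0|\ge1$ and $\alpha=(d-1)/2$. Then
\[
L_{n,\delta}(x_0,\bbB^d)=\fT_n(\xi_{\alpha,\delta}(t_0)).
\]
The extremal polynomials are the unimodular multiples of $R_n(\langle x,x_0\rangle/t_0)$.
\end{theorem}

We do not determine $L_{n,\delta}(x_0,\bbB^d)$ at interior points. Already for $d=1$, Akhiezer polynomials appear there \cite{EY}.

Both theorems follow from a single inequality on $\bbS^2$, in which the area of a set is replaced by its potential at $x_0$.

\begin{theorem}\label{thm:S2}
Let $x_0\in\bbS^2$, $P\in\cP_n$ and $|P(x_0)|=\fT_n(\xi)$ with $\xi>1$. Then
\begin{equation}\label{eq:S2}
\int_{\{x\in\bbS^2:\ |P(x)|\le1\}}\frac{\dd\sigma(x)}{1-\langle x,x_0\rangle}\le\arcoth\xi=\frac12\log\frac{\xi+1}{\xi-1}.
\end{equation}
\end{theorem}

The Chebyshev polynomial of any zone $a\le\langle x,x_0\rangle\le b$, $-1\le a<b<1$, gives equality in \eqref{eq:S2}. For this reason one inequality can serve all dimensions. It also gives the sharp Remez constants for Gegenbauer weights on the ball and for complex projective spaces, see Subsection \ref{sec:other}. In Section \ref{sec:Asymptotics} we describe the behaviour of the constants as $\delta\to0$ and $\delta\to1$, pass to integral norms, and prove a P\'olya-type area theorem.

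\section{Preliminaries}\label{sec:Prelim}

The proof of \eqref{eq:BG} in \cite{BG}, like that of the spherical estimate in \cite{DV}, has two steps:
\begin{itemize}
\item[(i)] integration in polar coordinates about $x_0$ gives a geodesic through $x_0$ that carries a large part of $E$;
\item[(ii)] a one-dimensional Remez inequality is applied on this geodesic.
\end{itemize}
This scheme does not give Theorem \ref{thm:main}. A spherical polynomial of degree $n$ can have a zero of order $2n$ on an individual great circle, as $(1-\langle x,e\rangle)^n$ does at $e$. A bound valid on each great circle must then grow like $(1-\delta)^{-2n}$, whereas the true growth is $(1-\delta)^{-n}$.

We therefore use all circles on $\bbS^2$ through $x_0$. Under the stereographic projection from $x_0$ they become the lines of the plane. In Subsection \ref{sec:Ahlfors} we prove a sharp inequality on one line, for the weight $|s-m|$ with a centre $m$ that depends on the polynomial and on the line. This weight is the Jacobian of a line turning about the point $m$. In Subsection \ref{sec:Sweep} we show that a line which at every moment turns about its own centre can be made to sweep out the whole plane.

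\subsection{A bounded analytic function with two prescribed zeros}\label{sec:Ahlfors}

For compact $F\subset\bbR$, the Ahlfors function of $\overline\bbC\setminus F$ is $\tanh\big(\frac14\int_F\frac{\dd s}{\zeta-s}\big)$, see Pommerenke \cite{Pom}. We use a variant in which the density changes sign at a median of $F$. The passage from exponential to Chebyshev growth at the end of the proof is the known refinement of the Bernstein--Walsh inequality for real sets, cf.\ \cite{Sch}.

\begin{lemma}\label{lem:line}
Let $r(s)=q(s)/(1+s^2)^n$, where $q$ is a real polynomial of degree at most $2n$, and let $r(\infty)=\fT_n(\xi)$, $\xi>1$. Put $F=\{s\in\bbR:|r(s)|\le1\}$. Then there is $m\in\bbR$ such that
\[
U:=\int_F\frac{|s-m|}{1+s^2}\,\dd s\le2\arcoth\xi .
\]
\end{lemma}

\begin{proof}
The set $F$ is compact, and we may assume that it has positive length. Choose $m$ so that
\begin{equation}\label{eq:median}
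\int_F\frac{\sgn(s-m)}{1+s^2}\,\dd s=0 .
\end{equation}
The function
\[
H(\zeta)=\frac12\int_F\frac{\sgn(s-m)}{s-\zeta}\,\dd s
\]
is analytic in the domain $\Omega=\overline\bbC\setminus F$, and $H(\infty)=0$. It is real on $\bbR\setminus F$, and for non-real $\zeta$
\[
|\Im H(\zeta)|\le\frac12\int_F\frac{|\Im\zeta|}{|s-\zeta|^2}\,\dd s<\frac\pi2 .
\]
Writing $1/(s\mp i)=\big((s-m)+(m\pm i)\big)/(1+s^2)$ and using \eqref{eq:median}, we get $H(i)=H(-i)=U/2$. Since $\tanh$ maps the strip $|\Im u|<\pi/4$ into the unit disk, the function
\[
f=\tanh\Big(\frac H2-\frac U4\Big)
\]
is analytic in $\Omega$ and satisfies
\[
|f|<1,\qquad f(\pm i)=0,\qquad |f(\infty)|=\tanh\frac U4 .
\]

Let $k\ge1$. The rational function $\fT_k\circ r$ has poles only at $\pm i$, of order at most $nk$, and its modulus is at most $1$ on $F$. Thus $(\fT_k\circ r)f^{nk}$ is analytic in $\Omega$, and the upper limit of its modulus at each point of $F$ is at most $1$. The maximum principle at $\infty$ gives
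\[
\fT_{nk}(\xi)\tanh^{nk}\frac U4\le1 .
\]
Taking the root of order $nk$ and letting $k\to\infty$, we obtain $\xi+\sqrt{\xi^2-1}\le\coth(U/4)$. The function $(u+1/u)/2$ increases on $[1,\infty)$, so
\[
\xi\le\frac12\Big(\coth\frac U4+\tanh\frac U4\Big)=\coth\frac U2 .\qedhere
\]
\end{proof}

\subsection{Sweeping the plane by a moving line}\label{sec:Sweep}

Let $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=(-\sin\theta,\cos\theta)$, and let $\dd A$ denote area. The formula for the area swept by a moving line, used below, is classical; it underlies Holditch's theorem, for example. The point of the lemma is that the centre of rotation may be prescribed separately on each line.

\begin{lemma}\label{lem:sweep}
Let $g\ge0$ be a bounded upper semicontinuous function on $\bbR^2$ with compact support, and set
\[
\Psi(\theta,p,m)=\int_\bbR|s-m|\,g(se_\theta+pe_\theta^\perp)\,\dd s .
\]
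Assume that for all $\theta,p\in\bbR$ there is $m\in\bbR$ with $\Psi(\theta,p,m)\le C$. Then $\int_{\bbR^2}g\,\dd A\le\pi C$.
\end{lemma}

\begin{proof}
Let $g$ vanish outside the disk $|y|\le r_0$. Replacing $m$ by the nearest point of $[-r_0,r_0]$ does not increase $\Psi$. The function $\Psi$ is convex in $m$, and by Fatou's lemma it is upper semicontinuous.

Fix $\varepsilon>0$. Every point $(\theta,p)$ has a neighbourhood in which $\Psi<C+\varepsilon$ holds with one constant $m\in[-r_0,r_0]$. We glue these constants by a smooth partition of unity. By convexity, the resulting smooth function $m(\theta,p)$ satisfies
\begin{equation}\label{eq:select}
|m(\theta,p)|\le r_0,\qquad \Psi(\theta,p,m(\theta,p))\le C+\varepsilon .
\end{equation}

Consider the differential equation
\begin{equation}\label{eq:ode}
p'(\theta)=-m(\theta,p(\theta)),\qquad 0\le\theta\le\pi .
\end{equation}
Its solutions exist on $[0,\pi]$, depend continuously on $p(0)$, and satisfy $|p(\pi)-p(0)|\le\pi r_0$. So $p(0)+p(\pi)$ is a continuous function of $p(0)$ that takes both signs. We fix a solution with $p(\pi)=-p(0)$ and put
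\[
\Lambda(\theta,s)=se_\theta+p(\theta)e_\theta^\perp .
\]
For each $y\in\bbR^2$, the function $\langle y,e_\theta^\perp\rangle-p(\theta)$ takes opposite values at $\theta=0$ and $\theta=\pi$, and so it has a zero. This means that $\Lambda$ maps $[0,\pi]\times\bbR$ onto $\bbR^2$. Further,
\[
\partial_s\Lambda=e_\theta,\qquad \partial_\theta\Lambda=(s+p')e_\theta^\perp-pe_\theta .
\]
By \eqref{eq:ode}, the modulus of the Jacobian of $\Lambda$ is $|s-m(\theta,p(\theta))|$. Every point is covered at least once, so the area formula and \eqref{eq:select} give
\[
\int_{\bbR^2}g\,\dd A\le\int_0^\pi\Psi\big(\theta,p(\theta),m(\theta,p(\theta))\big)\,\dd\theta\le\pi(C+\varepsilon).
\]
It remains to let $\varepsilon\to0$.
\end{proof}

\subsection{The two-dimensional sphere}

\begin{proof}[Proof of Theorem \ref{thm:S2}]
Multiply $P$ by a unimodular constant so that $P(x_0)>0$, and take the real part. This keeps $|P(x_0)|$ and can only enlarge the set $\{|P|\le1\}$. So let $P$ be real, $P(x_0)=\fT_n(\xi)$, and $x_0=(1,0,0)$. In the stereographic coordinate $y\in\bbR^2$,
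\[
x=\Big(\frac{|y|^2-1}{|y|^2+1},\ \frac{2y}{|y|^2+1}\Big),\qquad
\dd\sigma=\frac{\dd A(y)}{\pi(1+|y|^2)^2},\qquad 1-\langle x,x_0\rangle=\frac2{1+|y|^2}.
\]
Therefore
\begin{equation}\label{eq:stereo}
\frac{\dd\sigma(x)}{1-\langle x,x_0\rangle}=\frac{\dd A(y)}{2\pi(1+|y|^2)},\qquad P(x)=\frac{Q(y)}{(1+|y|^2)^n},
\end{equation}
where $Q$ is a real polynomial of degree at most $2n$. Since $P(x_0)>1$, the set $K=\{y:|P|\le1\}$ is compact. Put $g(y)=\mathbf 1_K(y)/(1+|y|^2)$.

On the line $y=se_\theta+pe_\theta^\perp$ we substitute $s=\tau\sqrt{1+p^2}$. Then $1+|y|^2=(1+p^2)(1+\tau^2)$. So the restriction of $P$ to this line is a function $r(\tau)$ as in Lemma \ref{lem:line}, with $r(\infty)=\fT_n(\xi)$. Moreover, the parameter $p$ drops out of the integral:
\[
\Psi\big(\theta,p,m\sqrt{1+p^2}\big)=\int_{\{|r|\le1\}}\frac{|\tau-m|}{1+\tau^2}\,\dd\tau .
\]
By Lemma \ref{lem:line}, the assumption of Lemma \ref{lem:sweep} holds with $C=2\arcoth\xi$. Thus
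\begin{equation}\label{eq:plane}
\int_K\frac{\dd A(y)}{1+|y|^2}\le2\pi\arcoth\xi ,
\end{equation}
which is \eqref{eq:S2} in view of \eqref{eq:stereo}.
\end{proof}

\section{Reduction to the two-dimensional sphere}\label{sec:Reduction}

Theorem \ref{thm:S2} can be averaged over the two-dimensional spheres and spheroids with a common axis. The result does not depend on the dimension.

\begin{lemma}\label{lem:average}
Let $\nu$ be a rotation invariant probability measure on $\bbR^N$, $N\ge2$. Let $P$ be a polynomial of degree at most $n$ on $\bbR\times\bbR^N$ with $|P(1,0)|=\fT_n(\xi)$, $\xi>1$, and put
\[
\mu(t)=\nu\big\{\eta\in\bbR^N:\ |P(t,\sqrt{1-t^2}\,\eta)|\le1\big\},\qquad -1\le t\le1 .
\]
Then
\begin{equation}\label{eq:average}
\int_{-1}^1\frac{\mu(t)}{1-t}\,\dd t\le2\arcoth\xi .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho\ge0$ and let $u,v\in\bbR^N$ be orthonormal. We apply Theorem \ref{thm:S2} to the polynomial $(t,x_1,x_2)\mapsto P(t,\rho x_1u+\rho x_2v)$ at the point $(1,0,0)$. In the coordinates $x_1+ix_2=\sqrt{1-t^2}\,e^{i\varphi}$ on $\bbS^2$ we have $\dd\sigma=\dd t\,\dd\varphi/(4\pi)$. Hence, with $\eta_\varphi=\rho(u\cos\varphi+v\sin\varphi)$,
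\[
\frac1{2\pi}\int_0^{2\pi}\!\!\int_{-1}^1\mathbf 1\big\{|P(t,\sqrt{1-t^2}\,\eta_\varphi)|\le1\big\}\,\frac{\dd t\,\dd\varphi}{1-t}\le2\arcoth\xi .
\]
Now let $(u,v)$ be a uniformly distributed orthonormal pair, and let $\rho$ be independent of it and distributed as $|\eta|$ under $\nu$. For each $\varphi$, the vector $\eta_\varphi$ has distribution $\nu$. Taking the expectation gives \eqref{eq:average}.
\end{proof}

To return from \eqref{eq:average} to the measure $\sigma$, we use a form of the bathtub principle \cite[Theorem 1.14]{LL}.

\begin{lemma}\label{lem:bathtub}
Let $w$ be a probability density on $[-1,1]$, $-1\le a<b<1$ and $\lambda>0$. Assume that $(1-t)w(t)>\lambda$ on $(a,b)$ and $(1-t)w(t)<\lambda$ outside $[a,b]$. Let $0\le\mu\le1$ satisfy \eqref{eq:average} with some $\xi>1$, and let $\int_{-1}^1\mu w\,\dd t\ge\int_a^bw\,\dd t$. Then
\[
\xi\le\xi_*:=\frac{2-a-b}{b-a},
\]
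and equality implies $\mu=\mathbf 1_{[a,b]}$ almost everywhere.
\end{lemma}

\begin{proof}
Put $\chi=\mathbf 1_{[a,b]}$ and note that
\begin{equation}\label{eq:log}
\int_a^b\frac{\dd t}{1-t}=\log\frac{1-a}{1-b}=2\arcoth\xi_* .
\end{equation}
The function $(\chi-\mu)\big(w-\lambda/(1-t)\big)$ is nonnegative almost everywhere. Therefore
\[
0\le\int_{-1}^1(\chi-\mu)w\,\dd t+\lambda\int_{-1}^1\frac{\mu-\chi}{1-t}\,\dd t\le2\lambda(\arcoth\xi-\arcoth\xi_*).
\]
Since $\arcoth$ is decreasing, $\xi\le\xi_*$. If $\xi=\xi_*$, the nonnegative function above vanishes almost everywhere, and so $\mu=\chi$ almost everywhere.
\end{proof}

\subsection{The sphere and the ball}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $|x_0|=1$, the polynomial $R_n(\langle x,x_0\rangle)$ is bounded by $1$ on a zone of measure $1-\delta$ and equals $\fT_n(\xi_{\alpha,\delta})$ at $x_0$. This gives the lower bound. We turn to the upper bound and the case of equality.

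\emph{The sphere.} Let $|P|\le1$ on $E$, $\sigma(E)\ge1-\delta$, and $|P(x_0)|=\fT_n(\xi)$ with $\xi>1$. We may assume that $x_0=(1,0)\in\bbR\times\bbR^d$. Write the points of $\bbS^d$ as $(t,\sqrt{1-t^2}\,\eta)$, $\eta\in\bbS^{d-1}$. Then $\dd\sigma=w_\alpha(t)\,\dd t\,\dd\nu(\eta)$, where $\nu$ is the uniform probability measure on $\bbS^{d-1}$. The function $\mu$ of Lemma \ref{lem:average} satisfies \eqref{eq:average}, and
\[
\int_{-1}^1\mu w_\alpha\,\dd t=\sigma\{|P|\le1\}\ge1-\delta .
\]
Lemma \ref{lem:bathtub}, applied to the Remez interval, gives $\xi\le\xi_{\alpha,\delta}$.

If $\xi=\xi_{\alpha,\delta}$, then $\{|P|\le1\}$ agrees with the zone $a\le t\le b$ up to a null set. The same is true of its subset $E$, because $\sigma(E)\ge1-\delta$. By continuity, $|P|\le1$ on the whole zone. Lemma \ref{lem:unique} in the Appendix now shows that $P=e^{i\gamma}R_n(t)$ on $\bbS^d$.

\emph{The ball.} The projection $\bbR^d\times\bbR^2\to\bbR^d$ takes the normalized surface measure of $\bbS^{d+1}$ to the normalized volume of $\bbB^d$ (Archimedes' theorem). The spaces $\bbS^{d+1}$ and $\bbB^d$ have the same $\alpha$. An admissible polynomial on $\bbB^d$, viewed as a function of $d+2$ variables, is admissible on $\bbS^{d+1}$. Hence $|P(x_0)|\le\fT_n(\xi_{\alpha,\delta})$ for all $x_0\in\bbB^d$.

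Suppose that equality holds, and let $\tilde x_0\in\bbS^{d+1}$ be a point over $x_0$. Then the lifted polynomial is $e^{i\gamma}R_n(\langle\,\cdot\,,\tilde x_0\rangle)$. By \eqref{eq:ab}, $|R_n(t)|<R_n(1)$ for $-1\le t<1$, so the modulus of the lifted polynomial is maximal only at $\tilde x_0$. But it is constant on the fibre over $x_0$. Thus this fibre is a single point, that is, $|x_0|=1$ and $\tilde x_0=(x_0,0)$. The claims about $P$ and $E$ follow from the spherical case.
\end{proof}

\subsection{Points outside the ball}

The idea is to replace the ball by an ellipsoid that has $x_0$ on its boundary and passes through the two rims of the extremal zone.

\begin{proof}[Proof of Theorem \ref{thm:ext}]
By Theorem \ref{thm:main} we may assume $t_0>1$. We write $x=(t,y)\in\bbR\times\bbR^{d-1}$ and $x_0=(t_0,0)$. Let $[a,b]$ be the Remez interval for $t_0$. The polynomial $R_n(t)$ is admissible and gives the lower bound. Put
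\[
\rho(t)=1-t^2+\beta(t-a)(t-b),\qquad \beta=\frac{t_0^2-1}{(t_0-a)(t_0-b)}>0 .
\]
By \eqref{eq:ab} we have $(a+b)t_0<0<1+ab$, which yields $\beta<1$. Thus $\rho$ is a concave quadratic polynomial, positive at $a$ and $b$, with $\rho(t_0)=0$. So $\rho(t)=(1-\beta)(t_0-t)(t-c)$ with $c<a$, and
\[
K=\{(t,y):\ |y|^2\le\rho(t)\}
\]
is an ellipsoid with vertex $x_0$.

Map $K$ affinely onto $\bbB^d$, so that the first coordinate $\tau$ of the image depends only on $t$ and $x_0$ goes to $(1,0)$. Then $(1-\tau)(1-\tau^2)^\alpha$ is a constant multiple of $(t_0-t)\rho(t)^\alpha$. Since $\rho(a)=1-a^2$ and $\rho(b)=1-b^2$, the latter function takes equal values at $a$ and $b$ by \eqref{eq:level}. Consequently, the image of $[a,b]$ is the Remez interval for the point $1$ and the parameter $\delta'$ given by
\[
1-\delta'=\frac{\vol Z'}{\vol K},\qquad Z'=K\cap\{a\le t\le b\}.
\]
The ratio defining $\xi$ is affine invariant, so $\xi_{\alpha,\delta'}=\xi_{\alpha,\delta}(t_0)$.

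Let $Z=\bbB^d\cap\{a\le t\le b\}$. We have $\rho(t)\le1-t^2$ on $[a,b]$ and $\rho(t)\ge1-t^2$ elsewhere. Hence $Z'\subset Z$ and $\bbB^d\setminus K=Z\setminus Z'$. If $E\subset\bbB^d$ and $\vol E\ge\vol Z$, then
\[
\vol(E\cap K)\ge\vol Z-\vol(Z\setminus Z')=\vol Z'.
\]
So every admissible polynomial for $(\bbB^d,\delta)$ is admissible for $(K,\delta')$. Theorem \ref{thm:main} for $K$ gives both the bound and the form of the extremal polynomials.
\end{proof}

\subsection{Other measures and spaces}\label{sec:other}

\begin{corollary}\label{cor:weight}
Let $d\ge2$ and $\ell\ge-1/2$. If in Problem \ref{prob} the measure on $\bbB^d$ is the probability measure proportional to $(1-|x|^2)^\ell\,\dd x$, then the Remez constant is $\fT_n(\xi_{\alpha,\delta})$ with $\alpha=\ell+(d-1)/2$.
\end{corollary}

\begin{proof}
A coordinate has the density $w_\alpha$, so $R_n$ gives the lower bound. For $\ell=-1/2$ the measure is the projection of the surface measure of $\bbS^d$, and Theorem \ref{thm:main} applies.

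For $\ell>-1/2$ it is the projection of the probability measure on $\bbB^{d+1}$ proportional to $(1-|\tilde x|^2)^{\ell-1/2}\,\dd\tilde x$. Any $x_0\in\bbB^d$ lifts to a boundary point of $\bbB^{d+1}$, which we rotate to $(1,0)$. In the coordinates $\tilde x=(t,\sqrt{1-t^2}\,\eta)$, $\eta\in\bbB^d$, the lifted measure is $w_\alpha(t)\,\dd t\,\dd\nu(\eta)$, with $\dd\nu$ proportional to $(1-|\eta|^2)^{\ell-1/2}\,\dd\eta$. It remains to apply Lemmas \ref{lem:average} and \ref{lem:bathtub}.
\end{proof}

The Brudnyi--Ganzburg bound turns out to be the exact Remez constant of the complex projective space.

\begin{corollary}\label{cor:CP}
Let $P(z)=\sum_{|j|=|k|=n}c_{jk}z^j\bar z^k$, $z\in\bbC^{d+1}$. If $|P|\le1$ on a subset of the unit sphere of normalized measure at least $1-\delta$, then $|P|$ is at most \eqref{eq:BG} on the unit sphere. This bound is attained.
\end{corollary}

\begin{proof}
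By unitary invariance it suffices to estimate $|P(1,0)|=\fT_n(\xi)$, $\xi>1$. Write $z=(z_0,z_1\omega)$, where $\omega\in\bbC^d$ is a unit vector and $|z_0|^2+|z_1|^2=1$. Put $t=|z_0|^2-|z_1|^2$ and $x_1+ix_2=2z_0\bar z_1$. For fixed $\omega$, the function $P$ is a form of degree $n$ in $|z_0|^2$, $|z_1|^2$, $z_0\bar z_1$, $\bar z_0z_1$. Hence it is a polynomial of degree at most $n$ in $(t,x_1,x_2)\in\bbS^2$.

The uniform measure is obtained by choosing $\omega$, $\arg z_0$, $\arg z_1$ uniformly and $t$ with the density $w(t)=d\,2^{-d}(1-t)^{d-1}$, all independently. Averaging \eqref{eq:S2} over $\omega$, we see that the conditional measure $\mu(t)$ of $\{|P|\le1\}$ satisfies \eqref{eq:average}. Lemma \ref{lem:bathtub} with $[a,b]=[-1,1-2\delta^{1/d}]$ gives the bound. It is attained by $\fT_n((2t-a-b)/(b-a))$, which becomes a form of the required type after homogenization by powers of $|z|^2$.
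\end{proof}

\section{Asymptotics}\label{sec:Asymptotics}

By Theorem \ref{thm:main},
\[
\cL_{n,\delta}(X)=\cosh\big(n\Phi_\alpha(\delta)\big),\qquad \Phi_\alpha(\delta)=\arcosh\xi_{\alpha,\delta}.
\]
We describe this quantity at both ends of the range of $\delta$ and draw some consequences.

\subsection{Small and large sets}

Put
\[
\kappa_\alpha=\max_{-1\le t\le1}(1-t)w_\alpha(t)=c_\alpha\frac{(2\alpha+2)^{\alpha+1}(2\alpha)^\alpha}{(2\alpha+1)^{2\alpha+1}},
\]
the maximum being attained at $t=-1/(2\alpha+1)$. We have $\kappa_0=1$ and $\kappa_\alpha\sim\sqrt{\alpha/\pi}$ as $\alpha\to\infty$.

\begin{proposition}\label{prop:asym}
For all $\delta\in(0,1)$,
\begin{equation}\label{eq:coth}
\xi_{\alpha,\delta}\le\coth\frac{1-\delta}{2\kappa_\alpha}.
\end{equation}
Moreover, with $\mathrm B$ denoting the beta function,
\begin{align}
\cL_{n,\delta}(X)&\sim\frac12\Big(\frac{4\kappa_\alpha}{1-\delta}\Big)^n,&&\delta\to1,\label{eq:small}\\
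\Phi_\alpha(\delta)&\sim2\big((\alpha+1)\mathrm B(\alpha+1,\alpha+1)\,\delta\big)^{1/(2\alpha+2)},&&\delta\to0.\label{eq:large}
\end{align}
\end{proposition}

\begin{proof}
On the Remez interval, $\lambda\le(1-t)w_\alpha(t)\le\kappa_\alpha$. By \eqref{eq:log},
\[
2\lambda\arcoth\xi_{\alpha,\delta}\le1-\delta\le2\kappa_\alpha\arcoth\xi_{\alpha,\delta}.
\]
The second inequality is \eqref{eq:coth}. As $\delta\to1$ we have $\lambda\to\kappa_\alpha$, so $\xi_{\alpha,\delta}\sim2\kappa_\alpha/(1-\delta)$. Since $\fT_n(\xi)\sim2^{n-1}\xi^n$, we get \eqref{eq:small}.

As $\delta\to0$ we have $a\to-1$ and $b\to1$. For $\alpha>0$, \eqref{eq:level} gives $2(1+a)^\alpha\sim(1-b)^{\alpha+1}$, while $a=-1$ for $\alpha=0$. In both cases $1+a=o(1-b)$. Using $c_\alpha^{-1}=2^{2\alpha+1}\mathrm B(\alpha+1,\alpha+1)$, we find
\[
\delta\sim\int_b^1w_\alpha\,\dd t\sim\frac{((1-b)/2)^{\alpha+1}}{(\alpha+1)\mathrm B(\alpha+1,\alpha+1)}.
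\]
Finally, $\xi_{\alpha,\delta}-1\sim1-b$, so $\Phi_\alpha(\delta)\sim\sqrt{2(1-b)}$, and \eqref{eq:large} follows.
\end{proof}

For the ball, \eqref{eq:large} supplies the exact constant in front of the order $\delta^{1/(d+1)}$ of \cite{KS,Kr}. The analogue of \eqref{eq:small} for the bound \eqref{eq:BG} has $d$ in place of $\kappa_\alpha\sim\sqrt{d/(2\pi)}$.

\begin{example}
For $\bbB^3$ and $\bbS^4$ we have $\alpha=1$. Put $u=(1-a)/2$ and $v=(1-b)/2$. Equations \eqref{eq:level} become $u^3-v^3=u^2-v^2=1-\delta$, and $u/v=(\xi+1)/(\xi-1)$. Hence the Remez constant is $\fT_n(\xi)$, where $\xi>1$ solves
\[
1-\delta=\frac{16\,\xi^3}{(3\xi^2+1)^2}.
\]
For $\delta=1/2$ this gives $\xi=3.35\ldots$, while the argument of $\fT_n$ in \eqref{eq:BG} is $8.69\ldots$ for $d=3$.
\end{example}

\subsection{Integral norms}

Dicke and Veseli\'c \cite{DV} proved that $\|P\|_{L^q(\bbS^d)}\le(c_d/\sigma(E))^{2n+1/q}\|P\|_{L^q(E)}$ for $q\ge1$. Theorem \ref{thm:main} gives the optimal exponent, as well as the exact exponential rate of the best constant.

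\begin{corollary}
Let $X=\bbS^d$ or $X=\bbB^d$, and $0<q<\infty$. If $P\in\cP_n$ and $\sigma(E)>0$, then
\begin{equation}\label{eq:Lq}
\max_X|P|\le\frac{(nq+1)^{1/q}(4\kappa_\alpha+2)^n}{\sigma(E)^{n+1/q}}\,\|P\|_{L^q(E)} .
\end{equation}
Furthermore, for $\delta\in(0,1)$,
\begin{equation}\label{eq:rate}
\lim_{n\to\infty}\frac1n\log\sup\Big\{\frac{\|P\|_{L^q(X)}}{\|P\|_{L^q(E)}}:\ P\in\cP_n,\ P|_X\not\equiv0,\ \sigma(E)\ge1-\delta\Big\}=\Phi_\alpha(\delta).
\end{equation}
\end{corollary}

\begin{proof}
Let $\max_X|P|=1$ and $C=4\kappa_\alpha+2$. Fix $s>0$ and put $u=\sigma\{|P|\le s\}$. If $0<u<1$, then Theorem \ref{thm:main} and \eqref{eq:coth}, together with $\coth v\le1+1/v$ and $\fT_n(\xi)\le(2\xi)^n$, give $1\le s(C/u)^n$. Thus $u\le Cs^{1/n}$, which is clear also for $u=0$ and $u=1$. Therefore
\[
\int_E|P|^q\,\dd\sigma\ge\int_0^\infty qs^{q-1}\big(\sigma(E)-Cs^{1/n}\big)_+\,\dd s=\frac{\sigma(E)^{nq+1}}{(nq+1)C^{nq}},
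\]
and \eqref{eq:Lq} is proved.

Let $\sigma(E)\ge1-\delta$ and let $\varepsilon>0$ be small. By Chebyshev's inequality, $|P|\le\varepsilon^{-1/q}\|P\|_{L^q(E)}$ on a set of measure at least $1-\delta-\varepsilon$. So the supremum in \eqref{eq:rate} is at most $\varepsilon^{-1/q}\cosh(n\Phi_\alpha(\delta+\varepsilon))$. Taking $P=R_n$ and the extremal zone, we see that it is at least $R_n(1-\varepsilon)\big(\int_{1-\varepsilon}^1w_\alpha\,\dd t\big)^{1/q}$. Letting $n\to\infty$ and then $\varepsilon\to0$ yields \eqref{eq:rate}.
\end{proof}

The polynomial $x_1^n$ and the sets $E=\{|x_1|\le\varepsilon\}$ show that the exponent $n+1/q$ in \eqref{eq:Lq} cannot be lowered, even with $\|P\|_{L^q(X)}$ on the left.

\subsection{The flat limit}

P\'olya \cite{Pol} proved that a monic polynomial of degree $n$ is bounded by $1$ on a real set of length at most $4\cdot2^{-1/n}$. Magnifying the sphere near the point opposite to $x_0$ gives a two-dimensional counterpart.

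\begin{corollary}
Let $Q(z)=\sum_{j,k=0}^nc_{jk}z^j\bar z^k$ with $c_{nn}=1$. Then the area of $\{z\in\bbC:|Q(z)|\le1\}$ is at most $4\pi\,2^{-1/n}$. Equality holds for $Q(z)=\fT_n(2^{1/n-1}|z|^2-c)$, $c\ge1$.
\end{corollary}

\begin{proof}
Regard $z$ as the stereographic coordinate. Each monomial $z^j\bar z^k$, $j,k\le n$, is a product of $n$ factors from $\{1,z,\bar z,|z|^2\}$, and each of these, divided by $1+|z|^2$, is an affine function on $\bbS^2$. Hence $P=Q(z/\varepsilon)/(1+|z|^2)^n$ belongs to $\cP_n$. For $0<\varepsilon<1$ we have $P(x_0)=\varepsilon^{-2n}=\fT_n(\xi_\varepsilon)$, where $\xi_\varepsilon\sim2^{1/n-1}\varepsilon^{-2}$ as $\varepsilon\to0$. Since $|P|\le1$ on $\varepsilon\{|Q|\le1\}$, Theorem \ref{thm:S2} in the form \eqref{eq:plane} gives
\[
\int_{\{|Q|\le1\}}\frac{\dd A(z)}{1+\varepsilon^2|z|^2}\le\frac{2\pi}{\varepsilon^2}\arcoth\xi_\varepsilon .
\]
The bound follows as $\varepsilon\to0$. In the stated example the set is an annulus or a disk, on which $|z|^2$ runs through an interval of length $4\cdot2^{-1/n}$.
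\end{proof}

\appendix

\section{Lemma on the extremal polynomial of a zone}

\begin{lemma}\label{lem:unique}
Let $-1\le a<b<1$, $R(t)=\fT_n((2t-a-b)/(b-a))$ and $x_0\in\bbS^d$. If $P\in\cP_n$ satisfies $|P|\le1$ on $\{x\in\bbS^d:a\le\langle x,x_0\rangle\le b\}$ and $P(x_0)=R(1)$, then $P(x)=R(\langle x,x_0\rangle)$ on $\bbS^d$.
\end{lemma}

\begin{proof}
For a unit vector $\omega\perp x_0$ write
\[
P(x_0\cos\theta+\omega\sin\theta)=A(\cos\theta)+\sin\theta\,B(\cos\theta),\qquad \deg A\le n,\quad \deg B\le n-1 .
\]
Applying the assumption at $\theta$ and $-\theta$ and using the parallelogram law, we get
\begin{equation}\label{eq:par}
|A(t)|^2+(1-t^2)|B(t)|^2\le1,\qquad a\le t\le b .
\end{equation}
Let $b=\tau_0>\dots>\tau_n=a$ be the points at which $R(\tau_j)=(-1)^j$, and let $l_j$ be the corresponding Lagrange basis polynomials. Then $(-1)^jl_j(1)>0$, and
\[
\sum_{j=0}^nA(\tau_j)l_j(1)=A(1)=R(1)=\sum_{j=0}^n|l_j(1)| .
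\]
Since $|A(\tau_j)|\le1$, this forces $A(\tau_j)=(-1)^j$ for all $j$, so $A=R$. By \eqref{eq:par}, $B$ vanishes at the $n$ points $\tau_0,\dots,\tau_{n-1}\in(-1,1)$, and hence $B=0$.
\end{proof}

\end{document}
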